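\documentclass{amsart}

\usepackage{amssymb}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\IS}{\ensuremath{\mathrm{I}\Sigma_1}}
\newcommand{\BS}{\ensuremath{\mathrm{B}\Sigma_1}}
\newcommand{\RCA}{\ensuremath{\mathrm{RCA}_0}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\cL}{\mathcal{L}}

\title[Faltings's theorem in Peano arithmetic]{Faltings's theorem in a fragment of Peano arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Abstract: Faltings's theorem says a curve of genus at least two has finitely many points over any number field. We prove it in \IS, and so in Peano arithmetic. It follows that \IS\ proves Fermat's Last Theorem for a set of exponents of density one. The axioms will be hard to weaken. A proof in exponential function arithmetic, or from any true $\Pi_2$ axioms, even for a single curve, would give an algorithm to find the points of that curve over every number field.

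\section{Outline}

\citet{McLarty} brought Grothendieck's tools down to the strength of finite order arithmetic, with a view to proving theorems of number theory at still lower levels. The goal is first order Peano arithmetic (PA), which \citet{Macintyre} argues should suffice for Fermat's Last Theorem (FLT), or even exponential function arithmetic (EFA), as \citet{Friedman99} conjectures. Beside FLT the standing test case is the Mordell conjecture, proved by \citet{Faltings83}. \citet{Friedman00} posed the challenge of deciding whether EFA proves it, and expected this to be much easier than giving a constructive proof. \citet{Friedman10} raised the question for a list of systems running from Zermelo set theory down to PA and EFA. We know of no earlier proof in PA.

This paper proves Faltings's theorem in \IS, the fragment of PA with induction for $\Sigma_1$ formulas (Theorem~\ref{T:Faltings}). The theorem is proved as one sentence covering all curves and all number fields. Primitive recursive arithmetic (PRA) already proves a bound on the number of points. Conversely, a proof of finiteness in EFA or PRA would make the theorem effective (Theorem~\ref{T:effective}). So a positive answer to Friedman's challenge is at least as hard as the effective Mordell problem.

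The strategy is that of \citet{Vojta} as simplified by \citet{Bombieri}, with the gap principle of \citet{Mumford}. The standard account \citep{BG} rests on abelian varieties, the height machine, and the cohomology of surfaces. We replace those by linear algebra and the Riemann--Roch theorem for curves, and give the resulting proof in full.

Section~\ref{S:arith} fixes the axioms and the textbook facts we use. Sections~\ref{S:heights}--\ref{S:MW} construct the N\'eron--Tate pairing from heights of subspaces and prove the Mordell--Weil theorem for divisor classes. Section~\ref{S:Vojta} proves Vojta's inequality on a singular plane model, and Section~\ref{S:Faltings} deduces finiteness. Section~\ref{S:EFA} treats EFA. Section~\ref{S:Fermat} proves FLT for almost all exponents in \IS. Whether PA proves FLT for all exponents is left open.

\section{Arithmetic for Diophantine geometry}\label{S:arith}

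\subsection{The theories}

We argue in \RCA. Its first order theorems are those of \IS, and its $\Pi_2$ theorems are provable in PRA \citep[IX.1, IX.3]{Simpson}. It has induction and least number principles for $\Sigma_1$ and $\Pi_1$ formulas, the collection scheme \BS, and bounded $\Sigma_1$ comprehension. It allows definitions by primitive recursion, and by searches which provably end. Everything from here through Theorem~\ref{T:Faltings} is proved in \RCA.

One familiar step is unavailable. Given finitely many functions, each known to be bounded, \RCA\ cannot in general find a common bound. So a \emph{constant} always means a number computed by an algorithm which \RCA\ proves to halt. Its input is the curve, the number field, and bounds on any indices $n,m$ and degrees of divisors in the statement. It never depends on the points, functions, or places being estimated. The symbols $O(\ )$ refer to such constants. All real numbers below are computable, so an estimate with a given constant is $\Pi_1$ and can be iterated by $\Pi_1$ induction.

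\subsection{Textbook tools}\label{SS:tools}

Let $k$ be the field of algebraic numbers. We use three groups of elementary facts. Their usual proofs are algorithms and need no more than $\Sigma_1$ induction.

\emph{Algebra.} We use linear algebra, factorization of polynomials, finite Galois theory, and algebraic and real closures. We use quantifier elimination for algebraically closed fields and the Nullstellensatz, both obtained by eliminating one variable at a time. For field theory and quantifier elimination in \RCA\ see \citet{FSS} and \citet[II.9]{Simpson}. In particular a definable subset of an algebraically closed field is finite or cofinite. In the finite case its elements are roots of a nonzero polynomial computed from the definition.

\emph{Dedekind theory.} In a finite extension of $\mathbb{Q}$ or of $k(x)$ one reaches the maximal order by repeatedly enlarging an order, each step lowering the size or the degree of the discriminant. Ideals are matrices, and factor into primes by induction on the norm. This gives places, the product formula, and inertia groups. It also gives the Riemann--Roch theorem
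\[\ell(D)-\ell(K-D)=\deg D+1-g,\]
where $K$ is a canonical divisor and $\ell(D)=\dim L(D)$. Indeed a divisor is a pair of lattices, one over $k[x]$ and one over the local ring at infinity. Row reduction, which lowers a sum of degrees, gives a basis $\omega_i$ of the first such that suitable $x^{d_i}\omega_i$ form a basis of the second. The $x^j\omega_i$ with $0\le j\le d_i$ are a basis of $L(D)$. The dual basis under the trace does the same for $K-D$, and counting gives the formula. See \citet{Hess}. So the genus and the spaces $L(D)$ are computable.

\emph{Pigeonholes.} Algebraic numbers of bounded degree and height can be listed, since their minimal polynomials have bounded coefficients (Northcott). For a number field $F$ there is a constant $c_F$ with the next two properties, both proved by counting. See \citet[\S2.9]{BG} and \citet[V.1]{Lang}.
\begin{itemize}
\item (Siegel) Take a homogeneous linear system in $n$ unknowns, whose coefficients are integers of $F$ with all conjugates at most $a\ge1$ in absolute value. If its solution space has dimension at least $m\ge1$, it has a nonzero integral solution with all conjugates at most $(c_Fna)^{n/m}$.
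\item (Minkowski) Let $\mathfrak b$ be a fractional ideal, and give each complex embedding $\sigma$ a number $r_\sigma=r_{\bar\sigma}>0$. If $\prod r_\sigma\ge c_F\mathrm{N}\mathfrak b$, some nonzero $b\in\mathfrak b$ has all $|\sigma b|\le r_\sigma$.
\end{itemize}

\subsection{Local estimates}

The letter $v$ ranges over the places of any number field $F'$ containing the numbers at hand, with $|\ |_v$ extending a usual absolute value of $\mathbb{Q}$. Sums $\sum_v$ carry the weights $[F'_v:\mathbb{Q}_v]/[F':\mathbb{Q}]$. For a nonzero vector $\xi$ put
\[\|\xi\|_v=\max_i|\xi_i|_v,\qquad H(\xi)=\sum\nolimits_v\log\|\xi\|_v\ \ge 0.\]
A polynomial is treated as its vector of coefficients. Let $\epsilon_v$ be $2$ for archimedean $v$ and $1$ otherwise.

Write $X_v\ll Y_v$ if, for a constant positive integer $M$, we have $X_v\le MY_v$ at archimedean $v$ and $X_v\le |M|_v^{-1}Y_v$ elsewhere. On taking logarithms and summing, the error is at most $2\log M$. Write $\asymp$ for $\ll$ in both directions.

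\begin{lemma}\label{L:null}
If given polynomials $Z_i$ over $k$ have no common zero, then $\max|Z_i(\xi)|_v\gg1$ for all $\xi$ with $\|\xi\|_v\le1$. If they are forms of degree $d$ with no nontrivial common zero, then $\max|Z_i(\xi)|_v\gg\|\xi\|_v^d$ for all $\xi$.
\end{lemma}
\begin{proof}
Search for an identity $1=\sum Y_iZ_i$ and read $M$ from its coefficients. For forms, scale $\xi$ to make its largest coordinate $1$ and use the first case.
\end{proof}

\section{Heights on a curve}\label{S:heights}

\subsection{Functions with one pole}

Let $C$ be a curve of genus $g\ge1$ over a number field $F$, given by an absolutely irreducible equation in two variables. Its points are the places of its function field over $k$. Choose a point $\infty$ with $\ell(g\infty)=1$. Any point where the Wronskian of a basis of regular differentials is nonzero will do. We enlarge $F$ whenever convenient, beginning by making $\infty$ rational.

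Put $N=g+1$. There are functions $x,y$ over $F$ whose only poles are at $\infty$, of exact orders $N$ and $N+1$. Let $A$ be the ring of functions over $k$ with no pole except $\infty$. Call the pole order the \emph{degree}, and put $A_n=L(n\infty)$. Fix a basis of $A$, defined over $F$, with strictly increasing degrees. Norms $\|f\|_v$ refer to this basis. For $P\ne\infty$ put
\[\tau_v(P)=\max(1,|x(P)|_v)^{1/N},\qquad h(P)=\sum\nolimits_v\log\tau_v(P),\]
and put $h(\infty)=0$.

\begin{lemma}\label{L:gauss}
For $f,f'\in A_n$ and $P\ne\infty$,
\[\|ff'\|_v\asymp\|f\|_v\|f'\|_v,\qquad |f(P)|_v\ll\|f\|_v\,\tau_v(P)^n.\]
\end{lemma}
\begin{proof}
For the first, scale $f$ and $f'$ to have largest coordinate $1$. Since $A$ is a domain, Lemma~\ref{L:null} applies to the coordinates of $ff'$. The second need only be checked on the basis. As $\infty$ is the only pole of $x$, each $f\in A_n$ satisfies an equation $f^N+\sum_{i\ge1} a_i(x)f^{N-i}=0$ with $a_i$ a polynomial of degree at most $in/N$.
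\end{proof}

\subsection{Divisors as subspaces}

As in \citet{KM}, we represent an effective divisor $E$ by the subspace $W(n,E)=L(n\infty-E)$ of $A_n$. The \emph{base divisor} of a nonzero subspace $W\subseteq A_n$ is the largest effective $E$ with $W\subseteq W(n,E)$. A product of subspaces means the span of the products. Base divisors add under products.

\begin{lemma}\label{L:pencil}
If $W\subseteq A_n$ has base divisor $E$ and $m\ge n+2g$, then $WA_m=W(n+m,E)$.
\end{lemma}
\begin{proof}
Take any nonzero $f\in W$. Take $f'\in W$ with the least possible order at each point of $\dv f+n\infty$. Then $\min(\dv f,\dv f')=E-n\infty$, so $\max(\dv f,\dv f')$ has degree $n-\deg E$. Hence $fA_m\cap f'A_m$ has dimension $m-n+\deg E+1-g$. So $fA_m+f'A_m$ has dimension $m+n-\deg E+1-g$, which is the dimension of $W(n+m,E)$.
\end{proof}

Let $H(W)$ be the height of the Pl\"ucker coordinates of $W$, with $H(0)=0$. Given $v$, choose a Pl\"ucker coordinate of largest absolute value, and take the basis of $W$ for which the corresponding square submatrix is the identity. Call this the \emph{$v$-basis}. Its entries are ratios of Pl\"ucker coordinates, up to sign, so its members have norm $1$.

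Fix a local parameter $t$ at each point $P$. For $f\in W(n,E)$ let $\ev_P(f)$ be the value at $P$ of $t^{-i}f$, where $i$ is the multiplicity of $P$ in $E-n\infty$. This functional has kernel $W(n,E+P)$ and respects products. Let $\|\ev_P\|_v$ be its largest absolute value on the $v$-basis. Up to $\asymp$ this is its operator norm. Define
\[\mu(n,E;P)=H(W(n,E+P))-H(W(n,E)).\]
If $\ev_P$ is nonzero on $W(n,E)$ then
\begin{equation}\label{E:mu}
\mu(n,E;P)=\sum\nolimits_v\log\|\ev_P\|_v+O(1).
\end{equation}
To see this, let $\omega$ generate the top exterior power of $W(n,E)$. Its contraction $\omega'$ with $\ev_P$ generates that of the kernel. The ratio $\|\omega'\|_v/\|\omega\|_v$ does not depend on $\omega$, and computing it in the $v$-basis shows it is $\asymp\|\ev_P\|_v$.

If $n$ is a positive multiple of $N$ then $1$ and $x^{n/N}$ lie in $A_n$. So Lemma~\ref{L:gauss} gives $\mu(n,0;P)=nh(P)+O(1)$. This also holds at $\infty$, where the kernel is a coordinate subspace.

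\begin{lemma}\label{L:product}
Let $n,n',m$ be positive multiples of $N$ with $m\ge n+n'+2g$. If $\ev_P$ is nonzero on $W(n,E)$ and on $W(n',E')$, then
\[\mu(n,E;P)+\mu(n',E';P)+mh(P)\le\mu(n+n'+m,E+E';P)+O(1).\]
If $n\ge\deg E+2g$ and $n'\ge\deg E'+2g$, the two sides differ by $O(1)$.
\end{lemma}
\begin{proof}
Consider the products $ff'e$, with factors from the $v$-bases of $W(n,E)$, $W(n',E')$, and $A_m$. They lie in $W''=W(n+n'+m,E+E')$ and have norm $\ll1$. With \eqref{E:mu} this proves the inequality.

For the converse let $r,r',r''$ be the dimensions of $W(n,E),W(n',E'),W''$. Then $r,r'>g$. Take \emph{any} $r$-dimensional $V\subseteq A_n$, with base divisor $E_V$. A special divisor has $\ell\le g$, so $n\infty-E_V$ is nonspecial, and therefore $\deg E_V\le\deg E$. The same holds for any $r'$-dimensional $V'\subseteq A_{n'}$. By Lemma~\ref{L:pencil}, $\dim VV'A_m\ge r''$.

Bases of such $V,V'$ with prescribed identity submatrices are parametrized by an affine space. We have just shown that the $r''\times r''$ minors of the matrix of products $ff'e$ have no common zero on it. Apply Lemma~\ref{L:null} to each of these finitely many affine spaces. It follows that, for our $v$-bases, some minor is $\gg1$. By Cramer's rule each member of the $v$-basis of $W''$ is a combination of products $ff'e$ with coefficients $\ll1$. Now \eqref{E:mu} gives the reverse inequality.
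\end{proof}

\subsection{Intersection heights}

For effective $E$ let $n(E)$ be the least multiple of $N$ which is at least $\deg E+2g$. Define
\[\lambda(E,P)=n(E)\,h(P)-\mu(n(E),E;P).\]

\begin{lemma}\label{L:lambda}
\begin{enumerate}
\item If $n$ is a positive multiple of $N$ and $\ev_P$ is nonzero on $W(n,E)$, then $\mu(n,E;P)\le nh(P)-\lambda(E,P)+O(1)$. Equality holds, up to $O(1)$, if $n\ge\deg E+2g$.
\item $\lambda(E+E',P)=\lambda(E,P)+\lambda(E',P)+O(1)$.
\item $\lambda(P,Q)=\lambda(Q,P)+O(1)$ and $\lambda(\infty,P)=h(P)+O(1)$.
\item If $P\ne Q$ then $\lambda(P,Q)\ge-O(1)$.
\item If $E\sim E'$ then $\lambda(E,P)-\lambda(E,\infty)=\lambda(E',P)-\lambda(E',\infty)+O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Use Lemma~\ref{L:product} with $E'=0$ and $n'=2N$ to compare both $n$ and $n(E)$ with one larger multiple of $N$. (2) follows from (1) and the same lemma.

(3) Take $n=2N$. Since $H(W(n,P))=\mu(n,0;P)$, we get
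\[\lambda(P,Q)=nh(P)+nh(Q)-H(W(n,P+Q))+O(1),\]
which is symmetric. Also $\mu(n+N,N\infty;P)=\mu(n,0;P)$, as both sides refer to the same subspaces. So $\lambda(N\infty,P)=Nh(P)+O(1)$, and (2) applies.

(4) The functional $\ev_Q$ on $W(n,P)$ is the restriction of $\ev_Q$ on $A_n$.

(5) Let $n=n(E)$ and $\dv\varphi=E'-E$, so that $\varphi W(n,E)=W(n,E')$. Fix a nonzero $f_0\in W(n,E)$ and put $\rho_v=\|\varphi f_0\|_v/\|f_0\|_v$. From $(\varphi f)f_0=f(\varphi f_0)$ and Lemma~\ref{L:gauss} we get $\|\varphi f\|_v\asymp\rho_v\|f\|_v$ for all $f\in W(n,E)$. Multiplication by $\varphi$ identifies the two functionals $\ev_P$ up to a scalar, which the product formula removes. So $\mu(n,E';P)=\mu(n,E;P)-\sum_v\log\rho_v+O(1)$. The sum does not depend on $P$.
\end{proof}

\subsection{The height pairing}

Let $J$ be the group of divisor classes of degree zero. Write $[E]$ for the class of $E-(\deg E)\infty$. We write $P$ for $[P]$ inside pairings and norms, and put $\kappa=[K]$. Each $\alpha\in J$ is $[D_\alpha]$ for a unique effective divisor $D_\alpha$ of degree $g$ with greatest possible multiplicity at $\infty$. This makes $J$ a computable group. Let $J(F)$ be the subgroup fixed by Galois conjugation over $F$. It consists of the $\alpha$ with $D_\alpha$ defined over $F$.

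Fix $2g+1$ points and make them rational over $F$. Let $\Theta$ be the finite set of classes $-[Q_1+\dots+Q_g]$ with each $Q_i$ among them. Then
\begin{equation}\label{E:theta}
\text{for each $\alpha\in J$ some $\theta\in\Theta$ has $\ell(D_{\alpha+\theta})=1$.}
\end{equation}
Indeed start with $D_\alpha+g\infty$, which has $\ell=g+1$. Then $g$ times subtract one of the fixed points which is not a base point. There are never more than $2g$ base points.

The next theorem recovers the pairing of N\'eron and Tate \citep{Neron}. Its positivity is the Hodge index theorem of \citet{Faltings84} and \citet{Hriljac}, proved here by a filtration of $L(K)$.

\begin{theorem}\label{T:pairing}
There is a symmetric biadditive pairing $J\times J\to\mathbb{R}$ with $\pair\alpha\alpha\ge0$. Writing $|\alpha|^2=\pair\alpha\alpha$, it satisfies:
\begin{enumerate}
\item $\pair PQ=h(P)+h(Q)-\lambda(P,Q)+O(1)$.
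\item $|P|=\sqrt{2g\,h(P)}+O(1)$.
\item If $\ell(D_\alpha)=1$, each point of $D_\alpha$ has height $O(|\alpha|^2+1)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $B(P,Q)=h(P)+h(Q)-\lambda(P,Q)$ and extend it biadditively to divisors. By Lemma~\ref{L:lambda} it is symmetric up to $O(1)$, with $B(\infty,P)=O(1)$ and
\[B(E,P)=\lambda(E,\infty)-\lambda(E,P)+(\deg E)h(P)+O(1).\]
So $B(E,P)$ depends only on the linear equivalence class of $E$, up to $O(1)$. Since $D_\alpha+D_{\alpha'}\sim D_{\alpha+\alpha'}+g\infty$, the function $B(D_\alpha,D_\beta)$ is biadditive up to $O(1)$. Define $\pair\alpha\beta$ as the limit of $4^{-i}B(D_{2^i\alpha},D_{2^i\beta})$. It converges with error $O(4^{-i})$, and is symmetric and biadditive. This gives (1), and
\begin{equation}\label{E:lam}
\lambda(E,P)=(\deg E)h(P)+\lambda(E,\infty)-\pair{[E]}P+O(1).
\end{equation}

Now let $n=4N$ and choose an effective $E\sim n\infty-K-P-\infty$. It has degree $n-2g$, and $[E]=-\kappa-[P]$. Since $\ell(K)=\ell(K+P)=\ell(K+\infty)$, the spaces $W(n,E+P)$ and $W(n,E+\infty)$ both equal $W(n,E+P+\infty)$. Hence $\mu(n,E;P)=\mu(n,E;\infty)$. By Lemma~\ref{L:lambda}(1) and \eqref{E:lam} this says
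\begin{equation}\label{E:adj}
\pair PP+\pair\kappa P=2g\,h(P)+O(1).
\end{equation}

Next fix an effective $E_K\sim n\infty-K$. Suppose $D_\alpha=P_1+\dots+P_g$ has $\ell(D_\alpha)=1$, so that $\ell(K-D_\alpha)=0$. The spaces $W(n,E_K+P_1+\dots+P_i)$ then descend strictly from the fixed space $W(n,E_K)$ to $0$. The $g$ corresponding values of $\mu$ add up to $-H(W(n,E_K))$. By Lemma~\ref{L:lambda} and \eqref{E:lam}, the $i$-th value is at most
\[(2g-2)h(P_i)-\pair\kappa{P_i}-\sum_{j<i}\bigl(h(P_i)+h(P_j)-\pair{P_i}{P_j}\bigr)+O(1).\]
Add these, double the result, and use \eqref{E:adj} for the terms $\pair{P_i}{P_i}$. The result is
\begin{equation}\label{E:pos}
\pair\alpha{\alpha-\kappa}\ge2\sum\nolimits_i h(P_i)-O(1).
\end{equation}
For arbitrary $\alpha$ and $i\ge1$, apply this to $i\alpha+\theta$ with $\theta$ given by \eqref{E:theta}. Dividing by $i^2$ and letting $i$ grow shows $\pair\alpha\alpha\ge0$. So Cauchy--Schwarz holds. Then \eqref{E:adj} gives (2) and \eqref{E:pos} gives (3).
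\end{proof}

\begin{corollary}\label{C:northcott}
For each integer $t$ one can compute a finite subset of $J(F)$ containing every $\alpha\in J(F)$ with $|\alpha|\le t$.
\end{corollary}
\begin{proof}
Take $\theta$ as in \eqref{E:theta}. The points of $D_{\alpha+\theta}$ have bounded height, and have degree at most $g$ over $F$.
\end{proof}

\section{The Mordell--Weil theorem}\label{S:MW}

\subsection{Halving}

\begin{lemma}\label{L:halve}
The group $J[2]$ of classes killed by $2$ is finite and can be listed. Every class in $J$ is twice another.
\end{lemma}
\begin{proof}
Points other than $\infty$ are given by the values of finitely many generators of $A$. By Lemma~\ref{L:pencil}, for suitable $n$ the space $W(n,\sum P_i)$ is the product of the hyperplanes $W(2N,P_i)$ with some $A_m$. And $E\sim E'$ if and only if $fW(n,E)=f'W(n,E')$ for some nonzero $f,f'\in A_n$. So we can write a formula of field theory defining linear equivalence in any given degree. This defines $J$, with its group law, as a quotient of $C^g$. The condition $\ell(E)=1$ is definable too, as it says $E$ is the only effective divisor in its class.

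Consider the $x$-coordinates of points in the divisors $D_\alpha$ with $\alpha\in J[2]+\Theta$ and $\ell(D_\alpha)=1$. They form a definable subset of $k$. The pairing vanishes on $J[2]$, so their heights are bounded by Theorem~\ref{T:pairing}(3). The set is thus not cofinite, and can be listed. By \eqref{E:theta}, so can $J[2]$.

Let $\Omega$ be the algebraic closure of $k(t_1,\dots,t_g)$. By quantifier elimination the same formulas define a group $J(\Omega)$ with the same $2$-torsion. Call a $g$-tuple of points over $\Omega$ \emph{generic} if its $x$-coordinates are algebraically independent over $k$. The ring $A^{\otimes g}$ is a domain, as one sees from leading terms, and is integral over $k[x_1,\dots,x_g]$. So a generic tuple embeds it in $\Omega$. Hence all generic tuples satisfy the same formulas over $k$. A generic tuple $(P_j)$ has $\det(f_i(P_j))\ne0$ for a basis $f_i$ of $W(4N,E_K)$, and so $\ell(\sum P_j)=1$.

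Let $\gamma$ be the class of a generic tuple $(P_j)$. Given $\alpha\in J$, let $(Q_j)$ represent $\alpha+2\gamma$. Only finitely many tuples $(P_j')$ satisfy $\ell(\sum P'_j)=1$ and $\alpha+2[\sum P'_j]=[\sum Q_j]$, since $J[2]$ is finite. So the $P_j$ are algebraic over the coordinates of the $Q_j$, and $(Q_j)$ is generic. The case $\alpha=0$ shows that some generic tuple, and hence every one, has its class in $2J(\Omega)$. So for any $\alpha$ we have $\alpha+2\gamma\in2J(\Omega)$. By quantifier elimination $\alpha\in2J$.
\end{proof}

\subsection{Descent}

Enlarge $F$ so that $J[2]\subseteq J(F)$.

\begin{lemma}\label{L:weak}
There is a computable homomorphism $\chi$, with kernel $2J(F)$, from $J(F)$ to a finite group of constant order.
\end{lemma}
\begin{proof}
For $\alpha\in J(F)$ take $\beta$ with $2\beta=\alpha$, and put $\chi_\alpha(\sigma)=\sigma\beta-\beta\in J[2]$. Here $\sigma$ runs over the Galois group of any large enough finite Galois extension of $F$. Then $\chi_\alpha$ is a homomorphism independent of $\beta$. It is additive in $\alpha$, and vanishes just when $\alpha\in2J(F)$. We show it is unramified outside a constant.

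For each nonzero $T\in J[2]$ fix $f_T$ with divisor $2D_T-2g\infty$. It is not a square in $k(C)$. So by Lemma~\ref{L:null},
\begin{equation}\label{E:nonsquare}
\|f_T\varphi^2-\varphi'^2\|_v\gg\|\varphi'\|_v^2\qquad\text{for all }\varphi,\varphi'\in A_{4g}.
\end{equation}
Take $\psi\in A_{3g}$ with divisor $2D_\beta+D_{-\alpha}-3g\infty$. Suppose $\sigma$ is in the inertia group of a finite place $v$, and $\chi_\alpha(\sigma)=T\ne0$. Scale $\psi$ so its largest coordinate at $v$ is $1$. Then $\|\sigma\psi-\psi\|_v<1$.

The divisor $\sigma D_\beta-D_\beta-D_T+g\infty$ is principal. Write it as $\dv(\varphi/\varphi')$ with $\varphi'\in W(4g,D_\beta+D_T)$ and $\varphi\in A_{4g}$. Comparing divisors and rescaling $\varphi$, we get $(\sigma\psi)\varphi'^2=\psi f_T\varphi^2$. Thus
\[(\sigma\psi-\psi)\varphi'^2=\psi\,(f_T\varphi^2-\varphi'^2).\]
Lemma~\ref{L:gauss} and \eqref{E:nonsquare} now give $\|\sigma\psi-\psi\|_v\gg1$. So $v$ divides the constant $M$ of this estimate.

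In a basis of $J[2]$, each coordinate of $\chi_\alpha$ is therefore the quadratic character of some $a\in F^\times$ with even order at all primes not dividing $M$. Write $(a)=\mathfrak s\mathfrak b^{-2}$ with $\mathfrak s$ an integral ideal dividing $M$. Apply Minkowski's lemma to $\mathfrak b$ with $r_\sigma=c\,|\sigma a|^{-1/2}$, for a large enough constant $c$. It gives $b\ne0$ such that $ab^2$ is an integer with all conjugates at most $c^2$. So $a$ lies in a computed finite list of square classes.
\end{proof}

\begin{theorem}[Mordell--Weil]\label{T:MW}
The group $J(F)$ is finitely generated. There is a constant $r\ge1$ such that $J(F)\otimes\mathbb{Q}$ is spanned by $r$ elements.
\end{theorem}
\begin{proof}
The image of $\chi$ exists by bounded $\Sigma_1$ comprehension. By \BS\ it has a finite set of representatives $\alpha_i$, say with all $|\alpha_i|\le t$. Each $\alpha$ is $\alpha_i+2\alpha'$ for some $i$, with $|\alpha'|\le(|\alpha|+t)/2$. After $j$ repetitions the remainder has norm at most $t+2^{-j}|\alpha|$. So the $\alpha_i$ and the finite set given by Corollary~\ref{C:northcott} for $t+1$ generate $J(F)$.

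Let $2^r$ bound the order in Lemma~\ref{L:weak}, and let $\beta_1,\dots,\beta_r$ generate $J(F)$ modulo $2$. Modulo the $\beta_i$, the column $\gamma$ of generators satisfies $\gamma=2Z\gamma$ for an integer matrix $Z$. Since $\det(1-2Z)$ is odd, the $\beta_i$ span over $\mathbb{Q}$.
\end{proof}

The theorem passes down to the field $F$ we had before enlarging it. For \RCA\ proves that a decidable subgroup of $\mathbb{Z}^n$ is finitely generated: choose a largest independent set in it, and then minimize a determinant.

\section{Vojta's inequality on a plane model}\label{S:Vojta}

From now on $g\ge2$. In this section constants do not depend on the integers $d,d_1,d_2$, or on the degrees and orders of derivatives which grow with them.

The functions $1,y,\dots,y^{N-1}$ have distinct degrees modulo $N$. So $y$ satisfies an equation $\Phi(x,y)=0$, monic of degree $N$ in $y$, whose monomials have degree at most $N(N+1)$ in $A$. Rescale $y$ to make the coefficients algebraic integers. The ring $R=F[x,y]$ has a basis of \emph{monomials} $x^iy^j$ with $j<N$. Their degrees are distinct, and include every natural number except for
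\[p=N(N-1)/2=g(g+1)/2\le\tfrac34g^2\]
gaps, all less than $2p$. Let $R_n=R\cap A_n$.

This plane curve may be singular, and $p$ is its arithmetic genus. Vojta's argument has room for any $p<g^2$ in place of $g$. That lets us replace Riemann--Roch on a surface by a count of monomials.

\subsection{Functions with a pole on the diagonal}

Let $S=R\otimes_FR=F[x_1,y_1,x_2,y_2]$. It has degrees $\deg_1$ and $\deg_2$ in its two factors. Expand a nonzero $G\in S$ in monomials of the first factor, and let $\operatorname{lc}(G)\in R$ be the leading coefficient. This is multiplicative up to nonzero scalars. So $S$ is a domain, and both degrees extend to its fraction field. Put
\[u=x_1-x_2,\qquad u'=y_1-y_2,\qquad I=(u,u').\]
Let $\cL(a,b,d)$ be the space of fractions $s$ with $sI^d\subseteq S$, $\deg_1s\le a$, and $\deg_2s\le b$. It is cut out by linear conditions on $su^d\in R_{a+Nd}\otimes R_{b+Nd}$.

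\begin{lemma}\label{L:count}
If $1\le d_2\le d\le d_1$ then
\[\dim\cL(d_1-d,d_2-d,d)\ge d_1d_2-pd^2-O(d_1).\]
\end{lemma}
\begin{proof}
We first make two functions with a simple pole on the diagonal. Write $\Phi(x,Y)=(Y-y)\sum_{j<N}b_jY^j$, where $b_j\in R$ has degree at most $(N+1)(N-1-j)$. Put
\[w=u^{-1}\sum_{j<N} y_1^j\,b_j(x_2,y_2),\qquad w'=u^{-1}\sum_{j<N} x_1^{N-1-j}x_2^j\,y_1^j\,b_j(x_2,y_2).\]
Both sums have degree at most $N^2-1$ in each factor. We have $uu'w=\Phi(x_2,y_1)-\Phi(x_1,y_1)$, which is divisible by $u$. Also $w'-x_1^{N-1}w\in S$. So $w,w'\in\cL(e,e,1)$, where $e=N^2-1-N=2p-1$. On the diagonal, that is under multiplication $S\to R$, the elements $uw$ and $uw'$ become $\Phi_y$ and $x^{N-1}\Phi_y$. Here $\Phi_y\ne0$ is the partial derivative.

Put $T=ed+d_1+3p$. For $1\le j\le d$, restricting $su^j$ to the diagonal gives a linear map on $\cL(T,T,j)$ which kills $\cL(T,T,j-1)$. Apply it to $w^{j-i}w'^{\,i}(f\otimes f')$, for $0\le i\le j$ and monomials $f,f'\in R_{T-ej}$. The result is $\Phi_y^j\,x^{(N-1)i}ff'$. The degrees of $ff'$ fill the interval from $4p$ to $2(T-ej)$, of length at least $2p$, and $x^{N-1}$ has degree $2p$. So the image has dimension at least $2T-(2p-2)j-4p$. As $\dim\cL(T,T,0)\ge(T+1-p)^2$, summing gives
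\begin{equation}\label{E:big}
\dim\cL(T,T,d)\ge(T+d)^2-pd^2-O(T).
\end{equation}

Next, if $b+d\ge0$ then $\cL(a-1,b,d)$ has codimension at most $b+d+1$ in $\cL(a,b,d)$. To see this, send $s$ to the coefficient in $su^d$ of the first-factor monomial of degree $a+Nd$, or to $0$ if there is no such monomial. The kernel is $\cL(a-1,b,d)$. A nonzero value is $\operatorname{lc}(su^d)$. Now $u''=x_1y_2-x_2y_1$ lies in $I$, with $\operatorname{lc}(u'')=-x$ and $\deg_2u''=N+1$. So $x^d\operatorname{lc}(su^d)$ is a scalar multiple of $\operatorname{lc}(su''^d)$, which has degree at most $b+(N+1)d$. Thus the value lies in $R_{b+d}$, as required.

The same holds with the factors exchanged. Lowering $b$ from $T$ to $d_2-d$ therefore costs at most $(T+d-d_2)(T+d+1)$ dimensions. Then lowering $a$ from $T$ to $d_1-d$ costs at most $(T+d-d_1)(d_2+1)$. Subtract these from \eqref{E:big}, noting $T=O(d_1)$.
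\end{proof}

\subsection{Three estimates}

The \emph{index} of a power series $\sum c_{ij}t_1^it_2^j$ for weights $(r_1,r_2)$ is the least $i/r_1+j/r_2$ with $c_{ij}\ne0$. It is additive on products. Our first estimate is Roth's lemma in two variables.

\begin{lemma}\label{L:roth}
Let $\Psi(X,Y)\ne0$ have degrees at most $r_1\ge r_2\ge1$, and index $\vartheta$ at $(\xi_1,\xi_2)$ for these weights. If $\eta_i=H(1,\xi_i)>0$ then
\[\min(\vartheta,1)^2\le\frac{4r_2}{r_1}+4\bigl(H(\Psi)+O(r_1)\bigr)\Bigl(\frac1{r_1\eta_1}+\frac1{r_2\eta_2}\Bigr).\]
\end{lemma}
\begin{proof}
Suppose $U\ne0$ has degree at most $n$ and $U=(X-\xi)^iU_1$. Expand $(X-\xi)^{-i}$ as a binomial series in $X/\xi$ if $|\xi|_v\ge1$, and in $\xi/X$ otherwise. This gives $\|U_1\|_v\le\epsilon_v^n\|U\|_v\max(1,|\xi|_v)^{-i}$. So $iH(1,\xi)\le H(U)+n\log2$.

Write $\Psi=\sum_{i<t}\varphi_i(X)\psi_i(Y)$ with $t$ minimal, so $t\le r_2+1$. The determinant
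\[\Delta=\det\Bigl(\frac{\partial_X^i\partial_Y^j\Psi}{i!\,j!}\Bigr)_{i,j<t}\]
is a product $U(X)V(Y)$ of nonzero Wronskians, of degrees at most $tr_1$ and $tr_2$. Expanding it gives $H(U)+H(V)=H(\Delta)\le t(H(\Psi)+O(r_1))$. By the first paragraph its index is at most $t(H(\Psi)+O(r_1))(1/r_1\eta_1+1/r_2\eta_2)$.

Put $\vartheta'=\min(\vartheta,1)$. The entries in column $j$ have index at least $\max(0,\vartheta'-j/r_2)-r_2/r_1$. The average of $\max(0,\vartheta'-j/r_2)$ over $j<t$ is at least its average over $j\le r_2$, which is at least $\vartheta'^2/4$. So $\Delta$ has index at least $t(\vartheta'^2/4-r_2/r_1)$. Compare the two bounds.
\end{proof}

Call $P\ne\infty$ \emph{ordinary} if $\Phi(x(P),Y)$ has $N$ distinct roots. All points of height above some constant are ordinary. The $N$ points over $x(P)$ then have distinct values of $y$, and $t=x-x(P)$ is a local parameter at each. The second estimate is Eisenstein's theorem.

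\begin{lemma}\label{L:eis}
For ordinary $P$ there are $\rho_v(P)\ge1$ with $\sum_v\log\rho_v(P)=O(h(P)+1)$ such that, in any monomial of degree at most $n$, the coefficient of $t^m$ is $\ll\epsilon_v^n\tau_v(P)^n\rho_v(P)^m$. The constants do not depend on $n$ or $m$.
\end{lemma}
\begin{proof}
Write $y=y(P)+z$ with $z=\sum_{m\ge1}z_mt^m$. Dividing $\Phi(x(P)+t,y(P)+z)=0$ by $\Phi_y(P)$ gives $z=\sum\gamma_{ij}t^iz^j$. The sum has a constant number $q$ of terms, all with $2i+j\ge2$. Put $\Gamma_v=\max(1,|\gamma_{ij}|_v)$. Then $\sum_v\log\Gamma_v=O(h(P)+1)$, as it is the height of a fixed vector of polynomials in $x(P),y(P)$.

By induction $z_m$ is a polynomial in the $\gamma_{ij}$ of degree at most $2m-1$ with nonnegative integer coefficients. Their sum is at most $(2q)^{2m}$. Indeed, if all $\gamma_{ij}=1$ and $t=(2q)^{-2}$, induction shows each partial sum of $z$ is at most $1/(2q)$. So $|z_m|_v\le(\epsilon_v^{2q}\Gamma_v)^{2m}$. Now multiply $(x(P)+t)^i$ by $j<N$ copies of $y$. The coefficient of $t^m$ is a sum of at most $(m+1)^N\le2^{Nm}$ products. By Lemma~\ref{L:gauss} we may take $\rho_v(P)=\epsilon_v^{4q+N}\Gamma_v^2$.
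\end{proof}

The third estimate connects the plane model to the pairing. For $P,Q\ne\infty$ with $x(P)\ne x(Q)$ put $\Lambda(P,Q)=H(u(P,Q),u'(P,Q))$.

\begin{lemma}\label{L:link}
If $P$ is ordinary then $\Lambda(P,Q)\ge\pair PQ+Nh(Q)-O(h(P)+1)$.
\end{lemma}
\begin{proof}
The span of $x-x(P)$ and $y-y(P)$ in $A_{N+1}$ has base divisor $P$. Fix $m\ge N+1+2g$ with $n=N+1+m$ a multiple of $N$. By Lemma~\ref{L:pencil}, the products of these two functions with the basis of $A_m$ span $W(n,P)$. Choose a basis from the products, and a nonzero maximal minor $\delta$ of it. By Cramer's rule each member of the $v$-basis of $W(n,P)$ is a combination of the products with coefficients $\ll\tau_v(P)^{O(1)}/|\delta|_v$. Evaluate at $Q$ and sum over $v$. The product formula removes $\delta$, leaving
\[\mu(n,P;Q)\le\Lambda(P,Q)+mh(Q)+O(h(P)+1).\]
The left side is $(n-1)h(Q)-h(P)+\pair PQ+O(1)$, by Lemma~\ref{L:lambda}(1) and Theorem~\ref{T:pairing}(1).
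\end{proof}

\subsection{The inequality}

\begin{theorem}[Vojta]\label{T:Vojta}
There is a constant integer $c_0\ge2$ such that, if $P,Q\in C(F)$ have $h(P)\ge c_0$ and $h(Q)\ge c_0h(P)$, then $\pair PQ\le0.95\,|P|\,|Q|$.
\end{theorem}
\begin{proof}
Put $h_1=h(P)$ and $h_2=h(Q)$. We may assume $P$ and $Q$ are ordinary, and we have $x(P)\ne x(Q)$. Let $d$ be large in terms of $P$ and $Q$. Choose integers $d_1$ and $d_2$ within $1$ of
\[0.9\,gd\sqrt{h_2/h_1}\qquad\text{and}\qquad0.9\,gd\sqrt{h_1/h_2}.\]
For large $c_0$ we have $1\le d_2\le d\le d_1$. Since $0.81g^2-p\ge0.24$, Lemma~\ref{L:count} gives $\dim\cL(d_1-d,d_2-d,d)\ge d^2/5$ for large $d$.

\emph{A small function.} Following Bombieri, consider the linear system
\[Gu'^d=G'u^d,\qquad G,G'\in R_{d_1+Nd}\otimes R_{d_2+Nd}.\]
It has $O(d_1d)$ unknowns. Each $s\in\cL(d_1-d,d_2-d,d)$ gives a solution $(su^d,su'^d)$. The coefficients are integers with conjugates at most $\exp O(d)$, since $u$ and $u'$ act by fixed matrices on the free $F[x_1,x_2]$-module $S$. For large $d$, Siegel's lemma gives a nonzero integral solution with conjugates at most $\exp O(d_1)$. Put $s=G/u^d=G'/u'^d$. The second expression shows $\deg_is\le d_i-d$. So $\deg_iG\le d_i+(N-1)d$.

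\emph{Its norm.} Let $\mathcal N\ne0$ be the determinant of multiplication by $G$ on the $F[x_1,x_2]$-module $S$. Its degree in $x_i$ is at most $N\deg_iG$. Over any pair of ordinary values of $x$, it is the product of the $N^2$ power series expansions of $G$ at the pairs of points above them. Take the two values equal. At $N^2-N$ of the pairs $u'$ is a unit, so $u^d$ divides $G$ there. Hence
\[\Psi=\mathcal N/u^{(N^2-N)d}\]
is a polynomial. Its degree in $x_i$ is at most $Nd_i$. The coefficients of $\mathcal N$ are integers with conjugates at most $\exp O(d_1)$. Dividing by the power of $u$ is multiplying by a binomial series in $x_2/x_1$, so the same is true of $\Psi$. Thus $H(\Psi)=O(d_1)$.

\emph{Its index.} Let $\vartheta$ be the index of $\Psi$ at $(x(P),x(Q))$ for weights $(Nd_1,Nd_2)$. For large $d$, Lemma~\ref{L:roth} gives
\[\min(\vartheta,1)^2=O(h_1/h_2+1/h_1)=O(1/c_0).\]
So $\vartheta=O(c_0^{-1/2})$ once $c_0$ is large. Since $u$ is a unit at this point, $s$ expands as a power series at $(P,Q)$, with index at most $\vartheta$. Choose a nonzero coefficient $s_{ij}$ which attains the index. Then $i/d_1+j/d_2\le N\vartheta$. By minimality the corresponding coefficients of $G$ and $G'$ are
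\[G_{ij}=s_{ij}\,u(P,Q)^d,\qquad G'_{ij}=s_{ij}\,u'(P,Q)^d.\]

\emph{The comparison.} The last equations say $H(G_{ij},G'_{ij})=d\Lambda(P,Q)$. Bounding these coefficients by Lemma~\ref{L:eis}, we get
\[d\Lambda(P,Q)\le(d_1+Nd)h_1+(d_2+Nd)h_2+O(ih_1+jh_2)+O(d_1).\]
By Lemma~\ref{L:link} the terms $Ndh_2$ cancel, leaving
\[d\pair PQ\le(1+O(\vartheta))(d_1h_1+d_2h_2)+O(dh_1+d_1).\]
Divide by $d\sqrt{h_1h_2}$. For large $d$ this gives
\[\pair PQ\le\bigl(1.8g+O(c_0^{-1/2})\bigr)\sqrt{h_1h_2}.\]
By Theorem~\ref{T:pairing}(2), $|P||Q|=(2g+O(c_0^{-1/2}))\sqrt{h_1h_2}$. So a large enough constant $c_0$ works.
\end{proof}

\section{Faltings's theorem in \IS}\label{S:Faltings}

\subsection{Counting the points}

\begin{theorem}\label{T:count}
There is a constant $\nu$ such that every list of distinct points of $C(F)$ has length at most $\nu$.
\end{theorem}
\begin{proof}
Take $r$ and $\beta_1,\dots,\beta_r$ from Theorem~\ref{T:MW}, and put $t_0=(20r)^r$. Among any $t_0+1$ points of $C(F)$ with $|P|>0$, two have $\pair PQ>0.99|P||Q|$. To see this, approximate the Gram matrix of the $\beta_i$ by a positive definite rational matrix and diagonalize it. This places the points in Euclidean $r$-space, with inner products as accurate as we like. Scale them to unit vectors, and cut $[-1,1]^r$ into $t_0$ cubes of side $1/(10r)$. Two vectors in one cube have inner product at least $0.995$.

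For distinct $P,Q$, Lemma~\ref{L:lambda}(4) gives Mumford's inequality $\pair PQ\le h(P)+h(Q)+O(1)$. If the heights are large and within a factor $2$ of each other, the right side is at most $2.2\sqrt{h(P)h(Q)}$, while $|P||Q|\ge3.9\sqrt{h(P)h(Q)}$. So, after enlarging $c_0$, each interval $[t,2t]$ with $t\ge c_0$ contains the heights of at most $t_0$ points.

Now take any list of distinct points of height at least $c_0$. Heights are logarithms of real algebraic numbers, so we can sort the list by height. Select the first point, and then repeatedly the first point with at least $c_0$ times the height of the last one selected. By Theorem~\ref{T:Vojta} at most $t_0$ points are selected. Every point on the list has height in $[h(P),c_0h(P)]$ for some selected $P$. So the list has length at most $t_0^2\lceil\log_2c_0\rceil$. The points of height below $c_0$ can be listed by Northcott's theorem.
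\end{proof}

\subsection{Finiteness}

The statement in the next theorem is a single $\Pi_3$ sentence of first order arithmetic.

\begin{theorem}\label{T:Faltings}
\IS\ proves: for every number field $F$ and every absolutely irreducible $f\in F[X,Y]$ defining a curve of genus at least $2$, some finite list contains all solutions of $f=0$ in $F$.
\end{theorem}
\begin{proof}
Argue in \RCA. At most $(\deg f)^2$ solutions have $\partial f/\partial Y=0$. The others give distinct points of $C(F)$. So by Theorem~\ref{T:count} the $\Sigma_1$ formula ``there is a list of $j$ distinct solutions'' fails for some $j$. It holds for $j=0$. By $\Sigma_1$ induction it holds for some $j$ and fails for $j+1$. A list of that length $j$ contains every solution. Finally, \RCA\ is conservative over \IS.
\end{proof}

Computable bounds on the number of points are well known from Vojta's method. What the next corollary adds is that they have a finitist proof.

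\begin{corollary}
\emph{PRA} proves that a primitive recursive function of $F$ and $f$ bounds the number of solutions. For each particular $F$ and $f$, \emph{PRA} proves there are finitely many solutions.
\end{corollary}
\begin{proof}
That the algorithm for the bound halts, and that its output is a bound, are $\Pi_2$ theorems of \RCA. So they are theorems of PRA, and the algorithm computes a primitive recursive function. For particular $F$ and $f$ the bound is a numeral, and the induction on $j$ becomes a finite case distinction.
\end{proof}

\section{Could EFA prove it?}\label{S:EFA}

\subsection{Provability and effectivity}

Let $\mathcal T$ consist of \BS\ and all true $\Pi_2$ sentences. It includes EFA and PRA, with their function symbols read as defined. The next proof is in ordinary mathematics. It is in the tradition of Herbrand analysis, as in \citet{Luckhardt} on Roth's theorem and the witnessing theorem of \citet{KPT}. The added point is that the sets $C(F)$ form a directed family, which turns a bound on the number of corrections into an algorithm.

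\begin{theorem}\label{T:effective}
For a curve $C$ of genus at least $2$ over a number field $F_0$, these are equivalent:
\begin{enumerate}
\item $\mathcal T$ proves the sentence ``$C(F)$ is finite for every number field $F\supseteq F_0$.''
\item Some algorithm lists $C(F)$, given any number field $F\supseteq F_0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Given (2), that the algorithm halts and that its output is complete are true $\Pi_2$ sentences. They imply the sentence in (1).

Assume (1). Let $F_n$ be generated over $F_0$ by the first $n$ elements of $k$. Let $X_n$ be the set of codes of points of $C$ over $k$ which are rational over $F_n$. The $X_n$ are finite, uniformly decidable, and increase with $n$. And $\mathcal T$ proves that every $X_n$ is bounded. It suffices to compute a bound for $X_m$ from $m$.

Let $f$ be an increasing computable function with $f(a)>a$. An \emph{$f$-chain of length $j$ for $n$} is a sequence $n=a_0,a_1,\dots,a_j$ with $a_i\in X_n$ and $a_i>f(a_{i-1})$ for $i\ge1$.

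Suppose that for some $f$ the lengths of $f$-chains are bounded. Let $j$ be the greatest length which occurs for infinitely many $n$. There is $n_0$ such that no $n\ge n_0$ has a longer chain. Given $m$, search for some $n\ge\max(m,n_0)$ with a chain of length $j$. The search ends. The chain cannot be extended, so $f(a_j)$ bounds $X_n\supseteq X_m$. This is the required algorithm.

Otherwise every $f$ has chains of all lengths. By compactness there is an elementary extension of $\mathbb{N}$ with a bounded sequence $a_0,a_1,\dots$ such that $a_i\in X_{a_0}$ and $a_i>f(a_{i-1})$ for all $i\ge1$ and all standard computable $f$. The elements below some $a_i$ form a proper cut closed under every standard computable function. The cut satisfies each true $\Pi_2$ sentence, since least witnesses are computable. Being a proper cut closed under multiplication, it satisfies \BS\ \citep{Kaye}. It contains the computations verifying $a_i\in X_{a_0}$. So it is a model of $\mathcal T$ in which $X_{a_0}$ is unbounded, contrary to (1).
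\end{proof}

\subsection{Friedman's conjecture}

The conjecture of \citet{Friedman99} covers every arithmetical theorem published in the \emph{Annals of Mathematics}, and \citet{Vojta} proved Faltings's theorem there. So the conjecture implies (2) for every curve. We know of no curve for which (2) has been proved. \citet{AL} derive it from the Hodge, Tate, and Fontaine--Mazur conjectures.

The same proof applies to all curves at once, with $X_n$ the set of points on the first $n$ curves over their given fields. By Theorem~\ref{T:count} and $\Sigma_1$ induction, \IS\ proves that every finite list of curves of genus at least $2$ has finitely many rational points in all. The theory $\mathcal T$ proves this if and only if one algorithm finds the rational points of every such curve.

\section{How much of Fermat's Last Theorem is in PA?}\label{S:Fermat}

\subsection{Almost all exponents}

\citet{Smith} proved FLT for some small exponents in bounded existential induction. Because Theorem~\ref{T:Faltings} is uniform in the curve, it gives statements about all exponents together. The deduction of (2) and (3) from Faltings's theorem is due to \citet{Filaseta}, \citet{Granville}, and \citet{HB}.

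\begin{theorem}
\IS\ proves:
\begin{enumerate}
\item For every $n\ge4$, the equation $a^n+b^n=c^n$ has finitely many solutions in coprime positive integers.
\item For every $n\ge4$, FLT holds for all sufficiently large multiples of $n$.
\item The exponents for which FLT holds have density one.
\end{enumerate}
\end{theorem}
\begin{proof}
The curve $X^n+Y^n=1$ is absolutely irreducible by Eisenstein's criterion. For $n\ge4$ it has the independent regular differentials $dX/Y^{n-1}$ and $X\,dX/Y^{n-1}$. So Theorem~\ref{T:Faltings} gives (1).

Fix $z$. Adding the computed bounds of Theorem~\ref{T:count}, and using $\Sigma_1$ induction as before, we get one number $B$ bounding all coprime solutions with $4\le n\le z$. A coprime solution $(a,b,c)$ for exponent $nm$ gives the solution $(a^m,b^m,c^m)$ for exponent $n$. So $2^m\le B$. This proves (2).

It also shows that an exponent above $z\log_2B$ for which FLT fails has no prime factor $q$ with $5\le q\le z$. The numbers with no such factor form a periodic set of density
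\[\prod_{5\le q\le z}\Bigl(1-\frac1q\Bigr)\le3\Bigl(\sum_{i\le z}\frac1i\Bigr)^{-1}.\]
This tends to $0$ as $z$ grows, which proves (3).
\end{proof}

\subsection{What remains}

These arguments bound the number of solutions and do not show that it is zero. A proof of FLT in PA along the lines of \citet{Macintyre} must still treat modular forms and Galois representations. We have also not shown that EFA proves Theorem~\ref{T:count}. That would need elementary bounds throughout Sections~\ref{S:arith}--\ref{S:Vojta}, and Theorem~\ref{T:effective} is no obstacle to it.

\end{document}
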